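\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}

\newcommand\Cpx{{\mathbf C}}
\newcommand\Fb{{\mathbf F}}
\newcommand\Ints{{\mathbf Z}}
\newcommand\Reals{{\mathbf R}}
\newcommand\Gc{{\mathcal G}}
\newcommand\Mc{{\mathcal M}}
\newcommand\Rc{{\mathcal R}}
\newcommand\Sc{{\mathcal S}}
\newcommand\id{{\mathrm{id}}}
\newcommand\ovt{\mathbin{\overline\otimes}}

\begin{document}

\title[Non-free actions of free groups]{A classification of the crossed products
by non-free ergodic actions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the crossed product of a diffuse abelian von Neumann algebra by an ergodic,
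non-free action of a free group depends only on the orbit equivalence relation,
and we determine when two such factors are isomorphic.
The complete invariant is stable orbit equivalence in the finite case,
where the fundamental group is always $\Reals_+^*$, and orbit equivalence in the infinite case.
With the theorems of Popa--Vaes and Houdayer--Vaes on free actions, this settles the isomorphism problem
for all ergodic nonsingular actions of free groups on nonatomic spaces.
As applications, we treat amalgamated free products of hyperfinite algebras
over a common Cartan subalgebra and measure preserving actions of surface groups.
\end{abstract}

\maketitle

\section{Introduction}

Crossed products of abelian von Neumann algebras by free groups have been central to the classification
of factors since Popa's paper~\cite{P06a}, where they supplied some of the first II$_1$--factors with trivial
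fundamental group.
For free ergodic actions, uniqueness of the Cartan subalgebra was proved
by Ozawa and Popa~\cite{OP} in the profinite case,
by Popa and Vaes~\cite{PV} in the general probability measure preserving case,
and by Houdayer and Vaes~\cite{HV} in the nonamenable nonsingular case.
For free actions, therefore, isomorphism of the crossed products is the same thing as orbit equivalence.
By Gaboriau's theorem~\cite{G00}, the II$_1$--factors among them remember the rank of the group.

This paper concerns the algebras
\begin{equation}\label{eq:intro}
M=L^\infty(X)\rtimes\Fb_n,\qquad 2\le n\le\infty,
\end{equation}
for ergodic nonsingular actions that are \emph{not} essentially free.
Such actions are plentiful.
They include all actions of proper quotients of $\Fb_n$,
and every ergodic countable equivalence relation is the orbit relation of one of them.
Here $L^\infty(X)$ is not maximal abelian, and $M$ is built from the stabilizers as well as from the orbits.
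The problem is to decide which of these data, and whether $n$, can be read off from $M$.

Our main result (Theorem~\ref{thm:main}) solves this problem.
Two II$_1$--factors~\eqref{eq:intro} coming from non-free actions on nonatomic spaces are isomorphic if and only if
the actions are stably orbit equivalent, and two infinite factors of this sort are isomorphic if and only if
the actions are orbit equivalent.
None of them is isomorphic to the factor of a free action of a free group.
The ranks and the stabilizers play no further role.

The closest earlier results that we know of are
(i) Ueda's determination~\cite{U99}, \cite{U04} of the center, type and flow of weights of
amalgamated free products over Cartan subalgebras,
which were described by means of groupoids in~\cite{K04} and~\cite{U06},
(ii) the constructions of factors from equivalence relations by Shlyakhtenko~\cite{S99},
using operator valued semicircular systems,
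and by Deprez~\cite{De}, using an auxiliary factor with a rigid subalgebra, and
(iii) the theorem of Meesschaert and Vaes~\cite{MV} that the factor of a nonamenable icc Baumslag--Solitar group
remembers an equivalence relation attached to an abelian subalgebra.
Our proof that the orbit relation is an invariant follows the general plan of~\cite{MV}.
For the converse we need the recent theorem of OpenAI~\cite{OAI} (see also~\cite{S26b}) that
\begin{equation}\label{eq:OAI}
L(\Fb_2)\cong L(\Fb_\infty),
\end{equation}
which is the case of~\eqref{eq:intro} in which $X$ is a point.
We use only its statement.
The idea is that one cycle in the Schreier graphs can be traded for two free generators that act trivially
on a small corner, and there~\eqref{eq:OAI} applies.

As an application, we classify the amalgamated free products of hyperfinite algebras over a common diffuse Cartan subalgebra,
in the ergodic case where that subalgebra does not stay maximal abelian.
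We also show that the main theorem holds for probability measure preserving actions of surface groups.

\section{The von Neumann algebra of a graphing that has cycles}

Throughout, $(X,\mu)$ is a standard probability space without atoms and $A=L^\infty(X)$.
Sets and maps are Borel, null sets are neglected, and ``free'' means essentially free.
A \emph{partial transformation} is a bijection between subsets of $X$ that preserves null sets in both directions.
Equivalence relations are countable and nonsingular, in the sense of~\cite{FM}.
Two ergodic relations are \emph{stably isomorphic} if they have isomorphic restrictions to some non-null sets,
and two actions are (stably) orbit equivalent if their orbit relations are (stably) isomorphic.

A \emph{graphing} is a countable family $\Phi=(\phi_i)_{i\in I}$ of partial transformations, with repetitions allowed.
It makes $X$ into a graph, having one edge from $x$ to $\phi_i(x)$ for every $i$ and every $x$ in the domain of $\phi_i$.
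Loops and multiple edges may occur.
We call $\Phi$ a graphing \emph{of} the relation $\Rc$ if the components of this graph are the classes of $\Rc$,
and a \emph{treeing} if the components are trees.
The reduced edge paths form a discrete measured groupoid $\Gc(\Phi)$, the free groupoid on the edges.
Let $L(\Phi)$ be the von Neumann algebra of this groupoid (see~\cite{K04}, \cite{U06}).
It is generated by $A$ and partial isometries $u_i$ that implement the $\phi_i$,
and it has a faithful normal conditional expectation $E$ onto $A$ that vanishes on the nonempty reduced words in the $u_i$ and $u_i^*$.
Consequently,
\begin{equation}\label{eq:union}
L(\Phi\sqcup\Psi)=L(\Phi)*_AL(\Psi).
\end{equation}
If the $\phi_i$ are the free generators in an action of $\Fb_n$, then $L(\Phi)=A\rtimes\Fb_n$,
and $\Phi$ is a treeing exactly when the action is free.
The symbol $\cong_A$ will indicate an isomorphism that is the identity on $A$ and respects the expectations.

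\begin{thm}\label{thm:graphing}
For every ergodic relation $\Rc$ on $X$ there is a factor $\Mc(\Rc)\supset A$ with the following properties.
\begin{enumerate}[(a)]
\item If $\Phi$ is any graphing of $\Rc$ that is not a treeing, then $L(\Phi)\cong_A\Mc(\Rc)$.
\item If $Y\subseteq X$ is non-null, then $1_Y\Mc(\Rc)1_Y\cong\Mc(\Rc|_Y)$.
\item We have $\Mc(\Rc)=A\rtimes\Gamma$ for an action of $\Gamma=\Fb_\infty$ whose orbit relation is $\Rc$
and whose stabilizers $\Gamma_x$ are nonabelian. The relative commutant
\begin{equation}\label{eq:comm}
A'\cap\Mc(\Rc)=\int_X^\oplus L(\Gamma_x)\,d\mu(x)
\end{equation}
is finite and nonamenable, and its center is $A$.
\end{enumerate}
\end{thm}

The proof uses a few elementary changes of generators.
They are the Nielsen transformations of a free groupoid, and include the sliding of edges used in~\cite{G00}.

\begin{notation}
For $Y\subseteq X$, let $\Omega_Y$ be the graphing that consists of a countable infinity of copies of $\id_Y$.
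Write $\Phi\sim\Phi'$ if there is an isomorphism $\Gc(\Phi)\to\Gc(\Phi')$ that is the identity on $X$.
This implies $L(\Phi)\cong_AL(\Phi')$.
Each of the following operations on $\Theta$ preserves the $\sim$--class of $\Psi\sqcup\Theta$,
and each may be applied to infinitely many members of $\Theta$ at once.
\begin{enumerate}[(i)]
\item Replace a member by its restrictions to the sets of a countable partition of its domain.
\item Replace a member $\phi:Y\to Y'$ by $\id_Y$, provided that each $y\in Y$ is joined to $\phi(y)$ by a path in $\Psi$.
\item Replace $\id_Y$ by $\id_{Y'}$, provided that there is a partial transformation $\psi:Y\to Y'$
with each $y\in Y$ joined to $\psi(y)$ by a path in $\Psi$.
\item Replace a family of identity maps of subsets of $Y$ by $\Omega_Y$, provided that each point of $Y$ lies in infinitely many of these subsets.
\end{enumerate}
Indeed, (i) and (iv) only relabel the edges.
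In~(ii) we multiply each edge by a path in $\Psi$, and in~(iii) we conjugate it by one.
These substitutions are invertible, and the paths can be chosen measurably because there are only countably many words in $\Psi$.
\end{notation}

\begin{proof}[Proof of Theorem~\ref{thm:graphing}]
If $\Phi$ and $\Psi$ are graphings of $\Rc$, then (ii) and (iv) give
\[
\Phi\sqcup\Omega_X\sim\Phi\sqcup\Psi\sqcup\Omega_X\sim\Psi\sqcup\Omega_X.
\]
So we may define $\Mc(\Rc)=L(\Psi\sqcup\Omega_X)$, using any graphing $\Psi$ of $\Rc$.

Let $Y$ be non-null.
By ergodicity, there are partial transformations $\sigma_k$ with graphs in $\Rc$ and ranges in $Y$,
whose domains partition $X\setminus Y$.
Moving loops along these by (i) and (iii), and then applying (iv), we get
\begin{equation}\label{eq:slide}
\Psi\sqcup\Omega_X\sim\Psi\sqcup\Omega_Y
\end{equation}
for every graphing $\Psi$ of $\Rc$.

For~(a), since $\Phi$ is not a treeing, a non-null set of points lie on embedded cycles of its graph.
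(Cycles of length one or two are allowed.)
There are only countably many words in $\Phi$, so there are a non-null set $Z$ and a single word that traces
an embedded cycle $c_z$ from every $z\in Z$.
The vertices $z=w_0(z),w_1(z),\ldots,w_{m-1}(z)$ of $c_z$ are distinct, and each $w_k$ is a partial transformation.
After shrinking $Z$, the sets $w_k(Z)$ are pairwise disjoint, and then so are the cycles $c_z$.
By~(i), we may assume that the first edges of these cycles make up one member $\phi$ of $\Phi$, with domain $Z'$, say.
The other members form a graphing $\Psi$ that contains all the remaining edges of the cycles.
Therefore $\Psi$ is still a graphing of $\Rc$, and (ii) gives $\Phi\sim\Psi\sqcup(\id_{Z'})$.

Since $\Rc$ is ergodic and $\mu$ has no atoms, there are disjoint non-null sets $W,W'\subseteq Z'$
and a partial transformation $W'\to W$ with graph in $\Rc$.
By (i) and (iii),
\[
\Phi\sim\Psi'\sqcup(\id_W,\id_W),\qquad\text{where }\Psi'=\Psi\sqcup(\id_{Z'\setminus(W\cup W')}).
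\]
Now
\[
L(\id_W,\id_W)=\big(L^\infty(W)\ovt L(\Fb_2)\big)\oplus L^\infty(X\setminus W),
\]
with the expectation given by the trace of $L(\Fb_2)$.
The algebra $L(\Omega_W)$ has the same form, with $\Fb_\infty$ in place of $\Fb_2$.
So~\eqref{eq:OAI} yields $L(\id_W,\id_W)\cong_AL(\Omega_W)$.
Using~\eqref{eq:union} and~\eqref{eq:slide}, we conclude that
\[
L(\Phi)\cong_AL(\Psi')*_AL(\Omega_W)\cong_AL(\Psi'\sqcup\Omega_X)=\Mc(\Rc).
\]

For~(b), let $\Psi_0$ be a graphing of $\Rc|_Y$.
By~\eqref{eq:slide}, $\Mc(\Rc)$ is the algebra of the graphing $\Psi_0\sqcup(\sigma_k)_k\sqcup\Omega_Y$.
In its graph, every point outside $Y$ is a leaf, so a reduced path with both ends in $Y$ stays in $Y$.
Thus the restriction of its groupoid to $Y$ is $\Gc(\Psi_0\sqcup\Omega_Y)$, which proves~(b).

For~(c), by~\cite{FM} there is a graphing of $\Rc$ that consists of a sequence of transformations of all of $X$.
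Adjoining $\Omega_X$, we get an action of $\Gamma=\Fb_\infty*\Fb_\infty$ in which the second free factor acts trivially,
and whose crossed product is $\Mc(\Rc)$.
An element of the crossed product commutes with $A$ exactly when, for every $g$, its $g$th Fourier coefficient
is supported on the fixed points of $g$.
This gives~\eqref{eq:comm}.
The groups $\Gamma_x$ are free and nonabelian, so the fibers are nonamenable II$_1$--factors and the center is $A$.
Finally, the center of $\Mc(\Rc)$ is contained in that of~\eqref{eq:comm} and consists of invariant functions, so it is trivial.
\end{proof}

\section{Compressions in the measure preserving case}

The algebra $\Mc(\Rc)$ can be cut by a projection of $A$, which changes $\Rc$ as in Theorem~\ref{thm:graphing}(b).
It can also be cut by a projection that commutes with $A$ and is independent of it.
We will see that this second operation changes nothing.

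\begin{thm}\label{thm:fund}
If $\Rc$ is ergodic and preserves $\mu$, then $\Mc(\Rc)$ is a II$_1$--factor with fundamental group $\Reals_+^*$.
\end{thm}

\begin{notation}
Let $P\supseteq A$ be a von Neumann algebra with a faithful normal tracial state $\tau$ that extends $\mu$.
Let $e\in A'\cap P$ be a nonzero projection with $\tau(ae)=\tau(a)\tau(e)$ for all $a\in A$, and identify $Ae$ with $A$.
Let $\beta=(\beta_n)_{n\ge1}$ be a sequence of trace preserving automorphisms of $A$, regarded as an action of $\Fb_\infty$.
We write
\[
P[e,\beta]=P*_{Ae\oplus\Cpx(1-e)}\big((A\rtimes_\beta\Fb_\infty)\oplus\Cpx\big)
\]
for the tracial amalgamated free product, where the two summands have weights $\tau(e)$ and $1-\tau(e)$,
and the second is omitted if $e=1$.
\end{notation}

This is an iterated HNN extension in the sense of~\cite{U05}.
It is generated by $P$ and elements $v_n$ such that $v_n^*v_n=v_nv_n^*=e$ and $v_na=\beta_n(a)v_n$ for $a\in A$.
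Writing $v_n^{-1}$ for $v_n^*$, we have
\begin{equation}\label{eq:HNN}
\tau(x_0v_{n(1)}^{\epsilon(1)}x_1\cdots v_{n(m)}^{\epsilon(m)}x_m)=0
\end{equation}
whenever $m\ge1$, $x_k\in P$, $\epsilon(k)=\pm1$, and $E_{Ae}(ex_ke)=0$ for each $k$ such that
$n(k)=n(k+1)$ and $\epsilon(k)=-\epsilon(k+1)$.
Here $E_{Ae}$ is the trace preserving expectation of $ePe$ onto $Ae$.
To see~\eqref{eq:HNN}, split each interior letter $ex_ke$ into its expectation and a centered part, and use freeness.
By the same splitting and induction on $m$, every word is a sum of an element of $P$ and of words as in~\eqref{eq:HNN}.
Hence these properties characterize $P[e,\beta]$ among tracial von Neumann algebras containing $P$.

\begin{lemma}\label{lem:HNN}
Let $(e,\beta)$ and $(f,\gamma)$ be two pairs as above.
\begin{enumerate}[(a)]
\item $P[e,\beta][f,\gamma]\cong P[f,\gamma][e,\beta]$.
\item $eP[e,\beta]e\cong(ePe)[e,\beta]$.
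\item If there are unitaries $w_n$ of $ePe$ with $w_na=\beta_n(a)w_n$ for all $a\in A$,
then $P[e,\beta]\cong P[e,\id]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both algebras in~(a) are $P[e,\beta]*_PP[f,\gamma]$.
In~(b), the corner is generated by $ePe$ and the $v_n$, and these satisfy~\eqref{eq:HNN}.

For~(c), we correct each $v_n$ by the unitary that is already present, as in the proof of Theorem~2.1(d) of~\cite{D11}.
The elements $y_n=w_n^*v_n$ are unitaries under $e$, commute with $A$ and, with $P$, generate $P[e,\beta]$.
For $x\in ePe$ we have
\[
y_nxy_n^*=w_n^*v_nxv_n^*w_n,\qquad y_n^*xy_n=v_n^*(w_nxw_n^*)v_n.
\]
Since $w_n$ normalizes $Ae$, conjugation by $w_n$ preserves $\ker E_{Ae}$.
So a word in the $y_n$ of the kind that occurs in~\eqref{eq:HNN} is also such a word in the $v_n$, and has trace zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fund}]
The state $\mu\circ E$ is a trace on $\Mc(\Rc)$.
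Let $Q=L(\Fb_\infty)$ and $P=A\ovt Q$, and let $\alpha$ be an action of $\Fb_\infty$ with orbit relation $\Rc$.
Then $\Mc(\Rc)=P[1,\alpha]$.
We will show that
\begin{equation}\label{eq:ef}
P[e,\alpha]\cong P[f,\alpha]
\end{equation}
for all nonzero projections $e,f\in Q$.

First we find, for each $n$, a unitary $w$ of $fP[e,\alpha]f$ with $wa=\alpha_n(a)w$.
Let $v=v_n\in P[e,\alpha]$.
By~\eqref{eq:HNN}, the algebras $eQe$ and $v(eQe)v^*$ are free, so they generate a II$_1$--factor $C$ with unit $e$.
It commutes with $A$.
Write $f$ as a finite sum $\sum_ky_ky_k^*$, for partial isometries $y_k\in Q$ with $e_k:=y_k^*y_k\le e$.
The projections $e_k$ and $ve_kv^*$ lie in $C$ and have the same trace, so there is $z_k\in C$ with
$z_k^*z_k=ve_kv^*$ and $z_kz_k^*=e_k$.
Then $y_kz_kvy_k^*$ is a partial isometry whose initial and final projections are both $y_ky_k^*$,
and $w=\sum_ky_kz_kvy_k^*$ is as required.

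By parts (c) and (a) of Lemma~\ref{lem:HNN}, we now have
\[
P[e,\alpha][f,\alpha]\cong P[e,\alpha][f,\id]\cong P[f,\id][e,\alpha].
\]
The characterization~\eqref{eq:HNN} shows that $P[f,\id]=A\ovt Q_f$, where
\[
Q_f=Q*_{\Cpx f+\Cpx(1-f)}\big(L(\Fb_\infty)\oplus\Cpx\big),
\]
again with the last summand omitted if $f=1$.
By Proposition~4.1 of~\cite{D11}, this amalgamated free product over a finite dimensional algebra is isomorphic to $L(\Fb_\infty)$.
After composing with an inner automorphism, we obtain an isomorphism $Q_f\to Q$ that sends $e$ to $e$.
Hence $P[f,\id][e,\alpha]\cong P[e,\alpha]$, and so
\[
P[e,\alpha][f,\alpha]\cong P[e,\alpha].
\]
The left side is symmetric in $e$ and $f$ by Lemma~\ref{lem:HNN}(a), and~\eqref{eq:ef} follows.

Let $e\in Q$ have trace $t\in(0,1]$.
Since $eQe\cong Q$ by~\cite{R92}, Lemma~\ref{lem:HNN}(b) gives $eP[e,\alpha]e\cong P[1,\alpha]$.
With~\eqref{eq:ef}, this says that $t$ is in the fundamental group of $\Mc(\Rc)$.
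\end{proof}

\section{Known results on intertwining}

Here we collect the tools for recovering $\Rc$ from $\Mc(\Rc)$.
The first is due to Ozawa~\cite{Oz06} for measure preserving actions and to Houdayer and Vaes in general.
Note that the action is not assumed to be free.

\begin{thm}[\cite{HV}]\label{thm:HV}
Let $M=A\rtimes\Gamma$ for a nonsingular action of a countable free group or a hyperbolic group $\Gamma$.
Let $B\subseteq M$ be an abelian von Neumann subalgebra that is the range of a faithful normal conditional expectation,
and suppose that $B'\cap M$ is not amenable.
Then there are a normal $*$--homomorphism $\theta:B\to A$, not necessarily unital, and a nonzero partial isometry $v\in M$
such that $bv=v\theta(b)$ for all $b\in B$.
\end{thm}

This is Theorem~B of~\cite{HV}.
There the homomorphism takes values in $M_n(A)$.
Since $B$ is abelian, one may diagonalize it and keep one entry, as is done in the proof of Theorem~2.5 of that paper.

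\begin{notation}
Let $Y\subseteq X_1$ and let $\kappa:Y\to X_2$ be a map under which null sets have null preimages.
We write $\kappa^*:L^\infty(X_2)\to L^\infty(X_1)$ for the map that sends $a$ to the function equal to $a\circ\kappa$ on $Y$ and to $0$ elsewhere.
Every normal $*$--homomorphism between these algebras has this form.
\end{notation}

\begin{lemma}\label{lem:fourier}
Let $\kappa:Y\to X$ be as above, with $Y\subseteq X$.
Suppose that $x\in A\rtimes\Gamma$ is nonzero and $ax=x\kappa^*(a)$ for all $a\in A$.
Then there are $g\in\Gamma$ and a set $Z\subseteq Y$ such that $x1_Z\ne0$ and $\kappa(z)=gz$ for $z\in Z$.
\end{lemma}
\begin{proof}
Choose $g$ with $c:=E(u_g^*x)\ne0$, and let $Z$ be the support of $c$.
Then $x1_Z\ne0$.
Since $u_g^*au_g=a\circ g$, we have $(a\circ g)c=c\,\kappa^*(a)$ for all $a$.
Taking $a=1$ gives $Z\subseteq Y$.
Letting $a$ run over a countable family that separates points gives $\kappa=g$ on $Z$.
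\end{proof}

\section{Classification of the crossed products}

\begin{prop}\label{prop:rigid}
If $\Rc_1$ and $\Rc_2$ are ergodic and $\Mc(\Rc_1)\cong\Mc(\Rc_2)$, then $\Rc_1$ and $\Rc_2$ are stably isomorphic.
\end{prop}
\begin{proof}
Write $M=A_1\rtimes\Gamma_1=A_2\rtimes\Gamma_2$ as in Theorem~\ref{thm:graphing}(c), where $A_i=L^\infty(X_i)$.
Theorem~\ref{thm:HV} applies in both directions.
So there are nonzero $v,y\in M$ and maps $\pi:Y_1\to X_2$ and $\sigma:Y_2\to X_1$, with $Y_i\subseteq X_i$, such that
\[
av=v\pi^*(a)\quad(a\in A_2),\qquad by=y\sigma^*(b)\quad(b\in A_1).
\]
Since $M$ is a factor, $vb_0u_hy\ne0$ for some $b_0\in A_1$ and $h\in\Gamma_1$.
Replacing $y$ by $b_0u_hy$ and $\sigma$ by $h\sigma$, we may assume that $vy\ne0$.
We have $a(vy)=(vy)(\pi\sigma)^*(a)$ for $a\in A_2$.
By Lemma~\ref{lem:fourier}, there are $g\in\Gamma_2$ and $Z_2\subseteq X_2$ such that $y1_{Z_2}\ne0$ and $\pi\sigma=g$ on $Z_2$.

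From now on, let $\sigma$ denote its restriction to $Z_2$, and let $Z_1=\sigma(Z_2)$.
Then $\sigma$ is injective.
If $N\subseteq Z_2$ is null, then $\sigma(N)\subseteq\pi^{-1}(gN)$ is null.
Thus $\sigma^*$ is an isomorphism of $A_11_{Z_1}$ onto $A_21_{Z_2}$.
The polar part $r$ of $y1_{Z_2}$ satisfies
\[
r=1_{Z_1}r1_{Z_2}\ne0,\qquad br=r\sigma^*(b)\quad(b\in A_1).
\]
It follows that $e_1:=rr^*\in A_1'\cap M$ and $e_2:=r^*r\in A_2'\cap M$.
The center of $A_i'\cap M$ is $A_i$, and $be_1=0$ if and only if $\sigma^*(b)e_2=0$.
So, after shrinking $Z_1$ and $Z_2$, we may assume that $1_{Z_i}$ is the central support of $e_i$ in $A_i'\cap M$, for $i=1,2$.

We claim that $\sigma$ carries $\Rc_2|_{Z_2}$ onto $\Rc_1|_{Z_1}$.
Let $h\in\Gamma_1$ and let $W\subseteq Z_1\cap h^{-1}Z_1$ be non-null.
The projections $e_1$ and $u_h1_We_1u_h^*$ belong to $A_1'\cap M$ and have central supports $1_{Z_1}\ge1_{hW}$.
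Hence there is $c\in A_1'\cap M$ such that
\[
\xi:=e_1cu_h1_We_1\ne0.
\]
Then $x=r^*\xi r$ is nonzero and satisfies $ax=x\kappa^*(a)$ for $a\in A_2$,
where $\kappa$ is the restriction of $\sigma^{-1}h\sigma$ to $\sigma^{-1}(W)$.
By Lemma~\ref{lem:fourier}, we have $(\sigma^{-1}(w),\sigma^{-1}(hw))\in\Rc_2$ for a non-null set of $w\in W$.
Since $W$ was arbitrary, this holds for almost every $w\in Z_1\cap h^{-1}Z_1$.
So $\sigma^{-1}$ maps $\Rc_1|_{Z_1}$ into $\Rc_2|_{Z_2}$.
The same argument, with $r^*$ in place of $r$, gives the opposite inclusion.
\end{proof}

\begin{prop}\label{prop:notfree}
Let $M=L^\infty(X_1)\rtimes\Lambda$ for a free nonsingular action of a countable free group or a hyperbolic group $\Lambda$.
Then $M$ is not isomorphic to $\Mc(\Rc)$ for any ergodic $\Rc$.
\end{prop}
\begin{proof}
Suppose that $M=\Mc(\Rc)\supset A$.
By Theorem~\ref{thm:HV}, there are a set $Y\subseteq X_1$, a map $\pi:Y\to X$ and a nonzero partial isometry $v$ with $av=v\pi^*(a)$ for $a\in A$.
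Let $N=\pi^*(A)'\cap1_YM1_Y$.
Comparing Fourier coefficients, we see that $N$ is the von Neumann algebra of the relation
\[
\Sc=\{(y,y')\in Y\times Y\mid y'\in\Lambda y,\ \pi(y)=\pi(y')\}.
\]
So $L^\infty(Y)$ is a Cartan subalgebra of $N$.

We have $e:=v^*v\in N$ and $f:=vv^*\in A'\cap M$, and $v$ implements an isomorphism $eNe\cong f(A'\cap M)f$.
This algebra is finite.
Therefore, if $z$ is the central support of $e$ in $N$, then $Nz$ has a faithful normal semifinite trace that is finite on $e$.
The trace is semifinite on $L^\infty(Y)z$, because this is a maximal abelian subalgebra with expectation.
By Lemma~2.1 of~\cite{HV}, $e$ is then equivalent in $N$ to a projection of $L^\infty(Y)$.
Hence $f(A'\cap M)f$ has a Cartan subalgebra.
Disintegrating it over the center and using~\eqref{eq:comm}, we find a Cartan subalgebra in a nonzero corner of a free group factor.
This contradicts Voiculescu's theorem~\cite{V96}.
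\end{proof}

\begin{thm}\label{thm:main}
For $i=1,2$, let a countable free group $\Gamma_i$ act ergodically and nonsingularly on a standard probability space $X_i$ without atoms,
and let $M_i=L^\infty(X_i)\rtimes\Gamma_i$.
Then $M_1$ and $M_2$ are factors.
They are isomorphic if and only if one of the following holds:
\begin{enumerate}[(a)]
\item both actions are free, and they are orbit equivalent;
\item neither action is free, both have equivalent invariant probability measures, and they are stably orbit equivalent;
\item neither action is free, neither has an equivalent invariant probability measure, and they are orbit equivalent.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\Rc_i$ be the orbit relations.
The case of two free actions is known.
Each $M_i$ is then the factor of the relation $\Rc_i$.
Its Cartan subalgebra is unique up to automorphism, by~\cite{CFW} if $M_i$ is amenable
and by~\cite{PV} and Theorem~A of~\cite{HV} if it is not.
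So $M_1\cong M_2$ if and only if $\Rc_1\cong\Rc_2$.

If the $i$th action is not free, then $M_i$ is the factor $\Mc(\Rc_i)$, by Theorem~\ref{thm:graphing}(a).
If exactly one action is free, Proposition~\ref{prop:notfree} therefore shows that $M_1\not\cong M_2$.

Suppose that neither action is free.
If $M_1\cong M_2$, then $\Rc_1$ and $\Rc_2$ are stably isomorphic, by Proposition~\ref{prop:rigid}.
Moreover, $M_i$ is finite exactly when there is an equivalent invariant probability measure on $X_i$,
so either both actions have one or neither does.
In the first case we have~(b).
In the second we have~(c), because an ergodic relation without such a measure is isomorphic to the product of
any one of its restrictions with the transitive relation on a countably infinite set.

Conversely, (c) implies $M_1\cong M_2$ by Theorem~\ref{thm:graphing}(a).
If (b) holds and $\Rc_1|_{Y_1}\cong\Rc_2|_{Y_2}$, then Theorems~\ref{thm:fund} and~\ref{thm:graphing}(b) give
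\[
M_1\cong1_{Y_1}M_11_{Y_1}\cong\Mc(\Rc_1|_{Y_1})\cong\Mc(\Rc_2|_{Y_2})\cong1_{Y_2}M_21_{Y_2}\cong M_2.\qedhere
\]
\end{proof}

For free ergodic probability measure preserving actions of $\Fb_n$ with $2\le n<\infty$,
the factor determines $n$ and has trivial fundamental group~\cite{PV}.
Without freeness, the only distinction that survives is the one between finite and infinite rank.

\begin{cor}
For $2\le n\le\infty$, let $\mathcal C_n$ be the set of isomorphism classes of the factors $A\rtimes\Fb_n$ that come from
non-free ergodic actions preserving $\mu$.
All of these factors have fundamental group $\Reals_+^*$, and
\[
\mathcal C_2=\mathcal C_3=\mathcal C_4=\cdots\subsetneq\mathcal C_\infty.
\]
\end{cor}
\begin{proof}
The first assertion follows from Theorems~\ref{thm:graphing} and~\ref{thm:fund}.
The set $\mathcal C_\infty$ consists of all $\Mc(\Rc)$ with $\Rc$ ergodic and measure preserving.
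We claim that, for finite $n$, $\Mc(\Rc)\in\mathcal C_n$ if and only if $\Rc$ has finite cost.
By the induction formula of~\cite{G00}, finiteness of the cost is invariant under stable isomorphism,
so Proposition~\ref{prop:rigid} gives one implication.
By the same formula, a relation of finite cost is stably isomorphic to one of cost less than $2$.
An ergodic relation of cost less than $n$ is the orbit relation of a non-free action of $\Fb_n$ (see~\cite{LM}),
so Theorem~\ref{thm:main} gives the other implication.
Finally, free actions of $\Fb_\infty$ have infinite cost~\cite{G00}.
\end{proof}

\section{Amalgamated free products and actions of surface groups}

Let $(P_j)$ be a finite or countable family of hyperfinite von Neumann algebras with separable preduals,
each containing $A$ as a Cartan subalgebra, and let $\Rc_j$ be the associated relations on $X$.
Following~\cite{U04}, we call the relation $\Rc$ that they generate the \emph{canonical relation} of the
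amalgamated free product of the $P_j$ over $A$.

\begin{prop}
Let $M$ be this amalgamated free product.
Suppose that $\Rc$ is ergodic and that $A$ is not maximal abelian in $M$.
Then $M\cong_A\Mc(\Rc)$.
Thus, two finite factors of this kind are isomorphic if and only if their canonical relations are stably isomorphic,
and two infinite ones are isomorphic if and only if their canonical relations are isomorphic.
\end{prop}
\begin{proof}
By~\cite{CFW}, $\Rc_j$ is hyperfinite and $P_j$ is its (untwisted) von Neumann algebra.
So $P_j\cong_AL(\Phi_j)$ for a treeing $\Phi_j$ of $\Rc_j$, and $M\cong_AL(\bigsqcup_j\Phi_j)$.
If $\bigsqcup_j\Phi_j$ were a treeing, then $M$ would be the algebra of the relation $\Rc$, in which $A$ is maximal abelian.
Now apply Theorems~\ref{thm:graphing} and~\ref{thm:main}.
\end{proof}

For example, if $A$ is a Cartan subalgebra of a hyperfinite factor $P$ that is not of type~I, then
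the amalgamated free product of $k$ copies of $P$ over $A$ is the same for all $2\le k\le\infty$.

By a \emph{surface group} we mean the fundamental group of a closed orientable surface of genus at least two.
We need two more results from the literature.
The first, from~\cite{CGMT}, is that a locally finite, probability measure preserving graph whose components
are infinite and not two-ended has, almost everywhere, a measurable spanning forest all of whose components are one-ended.
The second, from~\cite{S26a}, is that if $a,b$ are free generators of $\Fb_2$, then
\begin{equation}\label{eq:Sh}
L(\Fb_2)=W^*(aba^{-1}b^{-1})*W^*(v)
\end{equation}
for some Haar unitary $v$.

\begin{thm}\label{thm:surface}
Let a surface group $\Gamma$ act ergodically on $X$, preserving $\mu$, with orbit relation $\Rc$.
If the action is not free, then $A\rtimes\Gamma\cong_A\Mc(\Rc)$.
Consequently, Theorem~\ref{thm:main} remains true if either or both of the actions in it is a probability measure
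preserving action of a surface group.
\end{thm}
\begin{proof}
Let $\Phi$ be the graphing given by the standard generators of $\Gamma$.
At every $x\in X$, attach a face along the closed path that the standard relator traces from $x$.
The groupoid of the action is the quotient of $\Gc(\Phi)$ by the relations that these faces impose.
The orbit of $x$ becomes a noncompact surface $\Sigma_x$, namely the covering of the closed surface that has fundamental group $\Gamma_x$.
The dual graph, whose vertices are the faces, is locally finite and measure preserving,
and its components have as many ends as the surfaces do.
By ergodicity, this number is almost everywhere constant.

Suppose first that it is not two.
Then we argue as is done in~\cite{CGMT} for free actions.
Take a spanning forest of the dual graph with one-ended components, and orient each component toward its end.
Each face $f$ has one outgoing dual edge, which crosses an edge $e_f$ of $\Phi$, and $e_f$ occurs exactly once in the boundary of $f$.
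The relation of $f$ expresses $e_f$ in terms of edges not crossed by the forest and of the edges $e_{f'}$,
for $f'$ a child of $f$.
Every face has finitely many descendants, so all the $e_f$ and all the relations can be eliminated recursively.
Thus the groupoid of the action is $\Gc(\Psi)$, where $\Psi$ consists of the edges not crossed by the forest.
Since the action is not free, $\Psi$ is not a treeing, and Theorem~\ref{thm:graphing}(a) applies.

Now suppose that the surfaces have two ends.
Almost no stabilizer is infinite cyclic.
Indeed, there are only countably many such subgroups, and one that occurred with positive probability would have only finitely many conjugates,
which is impossible in $\Gamma$.
A planar surface with two ends is an annulus, so $\Sigma_x$ is not planar, and it contains a one-holed torus.
Choose a finite subtree $T$ of the dual graph that includes every face meeting this torus.
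Eliminating the edges crossed by $T$ merges its faces into one polygon.
Each edge occurs at most twice in the boundary of the polygon, and if twice, then with opposite orientations.
Some two of these pairs are linked, for otherwise gluing the paired sides would give a planar surface containing the torus.
So, reading paths from left to right, the boundary has the form
\begin{equation}\label{eq:linked}
a\,p_1\,b\,p_2\,a^{-1}p_3\,b^{-1}p_4,
\end{equation}
for edges $a,b$ and paths $p_k$ that do not involve them.

Such configurations are of countably many combinatorial types.
Hence there are a non-null set $Z$ and a measurable family $(T_z)_{z\in Z}$ of such trees, all of one type,
where $z$ is the terminal vertex of the edge $a$.
After shrinking $Z$, the trees $T_z$ are pairwise disjoint.
Join every other face to a neighbor that is closer to $\bigcup_zT_z$, choosing measurably.
This partitions all the faces into trees, one for each $z\in Z$.
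They are finite, because $\mu$ is finite and invariant.
Merge each of these trees into a polygon.
We are left with one relation for each $z\in Z$.
It still has the form~\eqref{eq:linked}, and its edges $a$ and $b$ occur in no other relation.
Replace these two generators by
\[
a_z=(p_3p_2)^{-1}a,\qquad b_z=p_1bp_2,
\]
which are loops at $z$.
The relation becomes $a_zb_za_z^{-1}b_z^{-1}=c_z$, where $c_z=(p_1p_4p_3p_2)^{-1}$.

Let $\Psi$ be the graphing formed by the edges that remain, other than the $a_z$ and $b_z$.
It is a graphing of $\Rc$, and $c_z\in\Gc(\Psi)$.
Since $\Sigma_z$ is connected and noncompact, some edge lies between the polygon of $z$ and a different one.
That edge occurs exactly once in $c_z$, so $c_z$ has infinite order.
The groupoid of the action is therefore the free product of $\Gc(\Psi)$ and $\Gc(\id_Z,\id_Z)$,
amalgamated over the infinite cyclic groups generated by the commutators.
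By the normal form theorem for amalgamated free products,
\[
A\rtimes\Gamma\cong_AL(\Psi)*_CL(\id_Z,\id_Z),
\]
where $C=\big(L^\infty(Z)\ovt W^*(aba^{-1}b^{-1})\big)\oplus L^\infty(X\setminus Z)$.
By~\eqref{eq:Sh}, we have $L(\id_Z,\id_Z)=C*_AL(\id_Z)$.
Hence $A\rtimes\Gamma\cong_AL(\Psi)*_AL(\id_Z)$, and this is $\Mc(\Rc)$ by Theorem~\ref{thm:graphing}(a).

The last assertion is proved just as Theorem~\ref{thm:main} was,
since Proposition~\ref{prop:notfree} and Theorem~A of~\cite{HV} apply to hyperbolic groups.
\end{proof}

\begin{remark}
These results give many isomorphisms of group factors.
Let $K$ be a countably infinite abelian group, and let $G$ be a countable group of automorphisms of $K$ whose nonzero orbits are infinite.
Let $\Gamma\to G$ be a surjection with nontrivial kernel, where $\Gamma$ is a countable free group or a surface group.
Then $L(K\rtimes\Gamma)=L^\infty(\widehat K)\rtimes\Gamma$ depends neither on $\Gamma$ nor on the surjection.

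It does depend on the action of $G$, exactly through the stable orbit equivalence class of the dual action.
Take $K=\bigoplus_G\Ints/2\Ints$, so that the dual action is a Bernoulli shift.
Then all infinite amenable groups $G$ yield the same factor, by~\cite{CFW}.
On the other hand, two icc groups with property~(T) yield the same factor only if they are isomorphic,
by Popa's strong rigidity theorem~\cite{P06b}.
\end{remark}

\end{document}
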